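\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.55cm, right=2.55cm, bottom=3cm, top=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Scalar curvature and noncollapsing]{Scalar curvature, isoperimetry and noncollapsing for complex Monge-Amp\`ere equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the isoperimetric inequality with the Euclidean exponent for K\"ahler metrics whose volume density is bounded above and whose scalar curvature is bounded below. The constant stays uniform in many degenerations of the K\"ahler class and of the complex structure. This yields Euclidean volume noncollapsing and the Sobolev inequality with the critical exponent, in particular for degenerating constant scalar curvature K\"ahler metrics of bounded entropy.
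\end{abstract}

\maketitle

\section{Introduction}

Perelman's no local collapsing theorem \cite{P} bounds the volume of a geodesic ball along the Ricci flow from below by the Euclidean power of its radius, and the only curvature it involves is the scalar curvature. Guo and Song \cite{GS} sought a counterpart for K\"ahler metrics with prescribed volume form. In complex dimension $n$ they bounded the normalized volume of a ball of radius $r$ below by $c\,r^{2np/(p-n)}$, when the density is bounded in $L^1(\log L)^p$ with $p>n$ and the Ricci curvature is bounded below near the ball. Guo, Phong, Song and Sturm \cite{GPSS1,GPSS2} then proved volume estimates and $L^2$-Sobolev inequalities with no curvature assumption. See also \cite{GT,Vu}, and \cite{ZZ1} for the optimal exponents in that setting. These estimates do not reach the Euclidean exponents even for bounded densities, and without further assumptions they cannot (Example 3.1). The classical route to the Euclidean exponents is the isoperimetric inequality under a Ricci curvature lower bound \cite{Cr,Ga}.

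\medskip

The Euclidean exponents are needed for metrics whose Ricci curvature is not controlled. The compactness theorems for constant scalar curvature K\"ahler (cscK) and extremal metrics \cite{TV,CW} assume a uniform Sobolev inequality with the critical exponent. This has been verified for certain classes on del Pezzo surfaces through the Yamabe constant \cite{CLW}, and for polarized cscK surfaces it is equivalent to Euclidean noncollapsing \cite{ZZh}. In a fixed K\"ahler class it follows from the estimates of Chen and Cheng \cite{CC}, when the entropy and the absolute value of the scalar curvature are bounded. Those estimates compare the metric with a fixed smooth one, so they are not uniform when a singularity forms. We show that, once the density is bounded above, a lower bound for the scalar curvature can replace the Ricci bound.

\medskip

Let $X$ be a compact connected K\"ahler manifold of complex dimension $n$. Let $\theta\ge 0$ be a smooth closed $(1,1)$-form whose class is K\"ahler, and put $V=\int_X\theta^n$. Let $\Omega$ be a smooth volume form with $\int_X\Omega=1$, and write $\ric(\Omega)=-\ddbar\log\Omega$. We assume that for some $A\ge1$ and $\alpha\in(0,1]$,
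\begin{equation}\label{eqn:A}
\ric(\Omega)\le A\,\theta,
\end{equation}
\begin{equation}\label{eqn:alpha}
\int_X e^{-\alpha(\psi-\sup_X\psi)}\,\Omega\le A\quad\text{for all }\psi\in PSH(X,\theta).
\end{equation}
We consider K\"ahler metrics $\omega=\theta+\ddbar\varphi$ solving
\begin{equation}\label{eqn:MA}
(\theta+\ddbar\varphi)^n=Ve^F\Omega,\qquad \sup_X\varphi=0,
\end{equation}
with $F$ smooth. We write $g$ for the Riemannian metric of $\omega$, $R$ for its scalar curvature, $R_-=\max(-R,0)$, and $d\mu=\omega^n/V$. Our main result is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{eqn:A} and \eqref{eqn:alpha}, and let $q>n$. If $\omega$ solves \eqref{eqn:MA} with
$$F\le B,\qquad \|R_-\|_{L^q(\mu)}\le K,$$
then every open set $U\subset X$ with smooth boundary satisfies
\begin{equation}\label{eqn:iso}
\frac{\area_g(\partial U)}{\vol_g(X)}\ge c\,\min\{\mu(U),1-\mu(U)\}^{\frac{2n-1}{2n}},
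\end{equation}
where $c>0$ depends only on $n,q,A,\alpha,B$ and $K$. In particular this holds if $F\le B$ and $R\ge -K$.
\end{theorem}

No upper bound on $R$ is assumed, and the constant does not depend on $X$ or on $V$. Conditions \eqref{eqn:A} and \eqref{eqn:alpha} are automatic for a fixed K\"ahler form $\theta$ and a fixed $\Omega$ \cite{Ti}. To our knowledge the theorem is new already in that case. They also hold uniformly for K\"ahler classes approaching any nef class when $K_X$ is semi-ample, and along $\mathbb Q$-Gorenstein smoothings of klt varieties (Section \ref{section 4}). The curvature assumption is essential: without it no isoperimetric inequality holds, even when $\sup_X|F|$ is arbitrarily small (Example 3.2).

Theorem \ref{thm:main} gives the noncollapsing estimate in the form of Perelman's, with the Euclidean exponent and with a hypothesis on the scalar curvature only.

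\begin{corollary}\label{cor:main}
Under the assumptions of Theorem \ref{thm:main}, there are $c,C>0$ with the same dependence such that
\begin{equation}\label{eqn:volume}
\frac{\vol_g(B_g(x,r))}{\vol_g(X)}\ge c\,r^{2n}\quad\text{for all }x\in X,\ r\in(0,1],
\end{equation}
and, if $n\ge2$,
\begin{equation}\label{eqn:sob}
\Big(\int_X|v|^{\frac{2n}{n-1}}d\mu\Big)^{\frac{n-1}{n}}\le C\int_X(|\nabla v|^2+v^2)\,d\mu\quad\text{for all }v\in C^\infty(X).
\end{equation}
\end{corollary}

When the scalar curvature is bounded on both sides, the bound on $F$ can be replaced by an entropy bound. This is weaker than the $L^1(\log L)^p$ bound used in \cite{GS}.

\begin{theorem}\label{thm:main2}
Assume \eqref{eqn:alpha} and $-A\theta\le\ric(\Omega)\le A\theta$. If $\omega$ solves \eqref{eqn:MA} with
$$|R|\le K,\qquad \int_XFe^F\Omega\le B,$$
then \eqref{eqn:iso}, \eqref{eqn:volume} and \eqref{eqn:sob} hold with constants depending only on $n,A,\alpha,B$ and $K$.
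\end{theorem}

This supplies the Sobolev bound for degenerating cscK metrics in every dimension. It applies to the cscK metrics on smoothings constructed in \cite{PTT}. Theorem \ref{thm:main} applies, with no extra assumption, to the cscK metrics near the canonical class \cite{JSS}. Two restrictions should be noted. Our curvature hypotheses are global, while that of \cite{GS} is local. Also, \eqref{eqn:A} cannot hold uniformly if the classes shrink a curve on which $K_X$ is negative.

\smallskip

The idea of the proof is to run the K\"ahler-Ricci flow from $\omega$ and to carry noncollapsing backward in time, whereas Perelman's monotonicity carries it forward. At a definite time a rough estimate is available, from an auxiliary Monge-Amp\`ere equation as in \cite{GPT,GS,GPSS2}. Along the flow, the Fisher information of a solution of the heat equation obeys the same Riccati inequality as under nonnegative Ricci curvature \cite{BE,Ni}, up to an error equal to the rate at which the solution loses mass. The K\"ahler condition and the bound on $F$ make the total error finite. So entropy cannot decay faster than in $\mathbb C^n$, and a heat kernel that is too concentrated at a small scale would still be too concentrated at the unit scale. The resulting heat kernel bound gives \eqref{eqn:iso} by a version of Ledoux's semigroup argument \cite{Le}.

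The Bochner formulas we use on a Ricci flow are standard; see \cite{HN,Ba}. Uniform isoperimetric and Sobolev inequalities along a given K\"ahler-Ricci flow were proved in \cite{TQZ} for Fano manifolds and in \cite{ZZ2} for semi-ample $K_X$, respectively.

\smallskip

Section \ref{section 2} contains the proof of Theorem \ref{thm:main}, and Section \ref{section 3} the examples. In Section \ref{section 4} we prove Corollary \ref{cor:main} and Theorem \ref{thm:main2} and give the applications.

\section{Proof of Theorem \ref{thm:main}}\label{section 2}

We use the conventions $\Delta v=\tr_\omega\ddbar v$, $|\nabla v|^2=g^{i\bar j}v_iv_{\bar j}$ and $R=\tr_\omega\ric(\omega)$, which differ from the Riemannian ones by fixed factors. We write $\theta_u=\theta+\ddbar u$. All auxiliary Monge-Amp\`ere equations below have smooth solutions by Yau's theorem \cite{Y}. We need Ko\l odziej's estimate \cite{K,EGZ,DP} in the following uniform form.

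\begin{lemma}[{\cite[Theorem A]{DGG}}]\label{lemma L infinity}
Assume \eqref{eqn:alpha}. If $\theta_u>0$, $\theta_u^n=Vh\,\Omega$, $\sup_Xu=0$ and $\|h\|_{L^r(\Omega)}\le N$ for some $r>1$, then $|u|\le C(n,A,\alpha,r,N)$.
\end{lemma}

We will derive Theorem \ref{thm:main} from a statement that involves no background data.

\begin{theorem}\label{thm:intrinsic}
Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, with $V=\int_X\omega^n$ and $d\mu=\omega^n/V$. Let $p>n$, $\nu=\frac{np}{p-n}$, $\nu<q<\infty$ and $\Lambda\ge1$. Suppose that there are a smooth closed $(1,1)$-form $\gamma\ge0$ and a smooth function $G$ such that
\begin{enumerate}
\item[(i)] $\ric(\omega)-\gamma+\ddbar G\le\Lambda\omega$ and $|G|\le\Lambda$;
\item[(ii)] $\|(R-\tr_\omega\gamma)_-\|_{L^q(\mu)}\le\Lambda$;
\item[(iii)] $\int_X|\psi|^pd\mu\le\Lambda$ for every smooth $\psi$ with $\omega+\ddbar\psi>0$ and $\sup_X\psi=0$.
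\end{enumerate}
Then \eqref{eqn:iso} holds with $c=c(n,p,q,\Lambda)>0$.
\end{theorem}

We only need $\gamma=0$. Allowing $\gamma$ costs nothing, and it shows that (i) and (ii) include the case $\ric(\omega)\ge-K\omega$: take $\gamma=\ric(\omega)+K\omega$ and $G=0$.

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:intrinsic}]
We may assume $q<\infty$. Lemma \ref{lemma L infinity} gives $|\varphi|\le C$. We first bound $F$ from below. Choose a smooth $k\ge1+R_-$ with $\|k\|_{L^q(\mu)}\le K+2$, and solve
$$\theta_{u_0}^n=V\Omega,\qquad \theta_{u_1}^n=b^{-1}Vk^ne^F\Omega,\qquad \sup_Xu_0=\sup_Xu_1=0,$$
where $b=\int_Xk^nd\mu\in[1,(K+2)^n]$. Since $F\le B$, the function $k^ne^F$ is bounded in $L^{q/n}(\Omega)$. Hence $|u_0|+|u_1|\le C$. By \eqref{eqn:A} and the arithmetic-geometric mean inequality,
$$\Delta(F+A\varphi)\le k+An,\qquad \Delta(\varphi-u_1)\le n-\frac{k}{K+2},\qquad \Delta(\varphi-u_0)\le n-ne^{-F/n}.$$
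Thus $W=F+A\varphi+(K+2)(\varphi-u_1)+(\varphi-u_0)$ satisfies $\Delta W\le C-ne^{-F/n}$. At a minimum point of $W$ we get $F\ge-C$. Since $W-F$ is bounded, $F\ge-C$ on $X$.

Now $G=F+A\varphi$ is bounded, and
$$\ric(\omega)+\ddbar G=\ric(\Omega)+A\omega-A\theta\le A\omega.$$
This gives (i) with $\gamma=0$, and (ii) is assumed. If $\psi$ is as in (iii), then $\psi+\varphi$ is $\theta$-psh with supremum in $[-C,0]$. So $\int_Xe^{-\alpha\psi}d\mu\le C$ by \eqref{eqn:alpha} and $F\le B$. Hence (iii) holds for every $p$, and we fix $p$ so large that $\nu<q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intrinsic}]
The proof has six steps. Throughout, $c$ and $C$ are positive constants depending only on $n,p,q,\Lambda$.

\medskip

\noindent{\bf Step 1.} We set up the flow. Put
$$\beta=\Lambda\omega-\big(\ric(\omega)-\gamma+\ddbar G\big)\ge0,\qquad \hat\omega_t=(1-\Lambda t)\omega+t\beta,\qquad T_0=\frac1{2\Lambda}.$$
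Since $\hat\omega_t\ge\omega/2$ for $t\in[0,T_0]$, the equation
$$\partial_t\phi=f:=\log\frac{(\hat\omega_t+\ddbar\phi)^n}{e^{-G}\omega^n},\qquad \phi|_{t=0}=0,$$
has a smooth solution on $X\times[0,T_0]$ \cite{Cao,TZ}. The K\"ahler metrics $\omega_t=\hat\omega_t+\ddbar\phi$ satisfy
$$\partial_t\omega_t=-\ric(\omega_t)+\gamma,\qquad\omega_0=\omega.$$
From now on $\Delta$, $\nabla$ and $\tr$ refer to $\omega_t$. We write
$$\Box=\partial_t-\Delta,\qquad d\mu_t=\omega_t^n/V,\qquad S=R(\omega_t)-\tr\gamma.$$
Then $\partial_tf=-S$ and $\Box S=|\ric(\omega_t)-\gamma|^2\ge0$. For any smooth function $v$,
\begin{equation}\label{eqn:ddt}
\frac d{dt}\int_Xv\,d\mu_t=\int_X(\Box v-Sv)\,d\mu_t .
\end{equation}
The function $\kappa(t)=\max_XS_-(\cdot,t)$ is continuous and nonincreasing. Let $T$ be the largest number in $(0,T_0]$ with
\begin{equation}\label{eqn:T}
\int_0^T\kappa(t)\,dt\le1 .
\end{equation}
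We work on $[0,T]$. The constants will not depend on $T$, and a lower bound for $T$ will be proved in Step 5.

By \eqref{eqn:T} we have $f\le G+1$. Hence $\mu_t\le e\mu$ and $\phi\le C$. At a spatial minimum of $\phi$ we have $\omega_t\ge\omega/2$, so $f\ge-\Lambda-n\log2$ there. It follows that $|\phi|\le C$. Next,
$$S=\Lambda\tr\omega-\tr\beta-\Delta f,\qquad \Delta\phi=n-\tr\hat\omega_t\le n-\tfrac12\tr\omega .$$
So the function $\Phi=f+2\Lambda\phi$ satisfies
\begin{equation}\label{eqn:Phi}
\Delta\Phi\le-S+2\Lambda n,\qquad \partial_t\Phi=-S+2\Lambda f .
\end{equation}
In particular $\Box\Phi\ge2\Lambda(f-n)\ge2\Lambda\Phi-C$, and the maximum principle gives $\Phi\ge-C$. Therefore
\begin{equation}\label{eqn:bounds}
|f|+|\phi|+|\Phi|\le C\quad\text{on }X\times[0,T].
\end{equation}

\smallskip

\noindent{\bf Step 2.} We show that heat solutions keep a definite part of their mass. Let $u>0$ solve $\Box u=0$ on a subinterval of $[0,T]$, and put $m(t)=\int_Xu\,d\mu_t$. By \eqref{eqn:ddt}, $m'\le\kappa m$. For a lower bound, use the weight $w=e^{-\Phi/2}$. By \eqref{eqn:Phi} and \eqref{eqn:bounds},
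$$(\partial_t+\Delta)w=\Big(-\tfrac12\partial_t\Phi-\tfrac12\Delta\Phi+\tfrac14|\nabla\Phi|^2\Big)w\ge(S-C)w .$$
Hence
$$\frac d{dt}\int_Xuw\,d\mu_t=\int_Xu\,(\partial_t+\Delta-S)w\,d\mu_t\ge-C\int_Xuw\,d\mu_t .$$
Since $c\le w\le C$, we obtain
\begin{equation}\label{eqn:mass}
c\,m(s)\le m(t)\le e\,m(s)\quad\text{for }s\le t .
\end{equation}
Set $\rho=u/m$ and $a(t)=\int_X(S+\kappa)\rho\,d\mu_t\ge0$. Then $m'/m=\kappa-a$. By \eqref{eqn:T} and \eqref{eqn:mass}, there is a uniform constant $C_0$ with
\begin{equation}\label{eqn:a}
\int_s^ta(r)\,dr\le C_0 .
\end{equation}

\smallskip

\noindent{\bf Step 3.} We prove a logarithmic Sobolev inequality with the non-optimal exponent $\nu$. Fix $t\in[0,T]$ and a smooth $\rho>0$ with $\int_X\rho\,d\mu_t=1$. Its entropy and Fisher information are
$$\cE=\int_X\rho\log\rho\,d\mu_t,\qquad \cJ=\int_X\frac{|\nabla\rho|^2}{\rho}\,d\mu_t .$$
Solve $(\omega+\ddbar\psi)^n=\rho\,\omega_t^n$ with $\sup_X\psi=0$, and put
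$$Q=1+\sup_X|\phi|+\phi-(1-\Lambda t)\psi .$$
Then $\omega_t-\ddbar Q=(1-\Lambda t)(\omega+\ddbar\psi)+t\beta$. The arithmetic-geometric mean inequality, (iii) and Step 1 give
\begin{equation}\label{eqn:Q}
Q\ge1,\qquad\int_XQ^pd\mu_t\le C,\qquad -\Delta Q\ge n(1-\Lambda t)\rho^{1/n}-n .
\end{equation}
For any smooth $v$ and any $\lambda\ge0$, integration by parts gives
\begin{equation}\label{eqn:picone}
\int_X\frac{-\Delta Q}{Q+\lambda}\,v^2d\mu_t
=\int_X\Big(\frac{2v\,\mathrm{Re}\langle\nabla v,\nabla Q\rangle}{Q+\lambda}-\frac{v^2|\nabla Q|^2}{(Q+\lambda)^2}\Big)d\mu_t
\le\int_X|\nabla v|^2d\mu_t .
\end{equation}
Taking $v=\sqrt\rho$ and $\lambda=0$, we get $\int_X\rho^{1+1/n}Q^{-1}d\mu_t\le C(1+\cJ)$. Jensen's inequality for the probability measure $\rho\,d\mu_t$, used twice, gives
$$\frac{\cE}{n}-\int_X\rho\log Q\,d\mu_t\le\log(1+\cJ)+C,\qquad
p\int_X\rho\log Q\,d\mu_t-\cE\le\log\int_XQ^pd\mu_t\le C .$$
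Since $\frac1n-\frac1p=\frac1\nu$, we conclude that
\begin{equation}\label{eqn:weak}
\cE\le\nu\log(1+\cJ)+C .
\end{equation}

\smallskip

\noindent{\bf Step 4.} We show that entropy decays at most at the Euclidean rate. Let $u>0$ solve $\Box u=0$ on $[s,t_*]\subset[0,T]$. Let $m,\rho,a$ be as in Step 2, and let $\cE(t),\cJ(t)$ be the entropy and Fisher information of $\rho(\cdot,t)$. Let $\tau>0$ satisfy $\cJ(s)\le n/\tau$. We claim first that
\begin{equation}\label{eqn:J}
\cJ(t)\le\frac{ne^{C_0}}{\tau+t-s}.
\end{equation}
We claim also that if $\rho(\cdot,t)\le L\big(\frac{\tau}{\tau+t-s}\big)^n$ for all $t\in[s,t_*]$, then the deficit
$$\cD(t)=\log L+n\log\frac{\tau}{\tau+t-s}-\cE(t)\ge0$$
satisfies
\begin{equation}\label{eqn:D}
\cD(t)\le e^{C_0}\big(\cD(s)+nC_0+1\big).
\end{equation}

The Ricci term in the Bochner formula is cancelled by the variation of the metric. Thus, for any smooth $v$,
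\begin{equation}\label{eqn:bochner}
\Box|\nabla v|^2\le-|\nabla\nabla v|^2-|\nabla\bar\nabla v|^2+2\,\mathrm{Re}\langle\nabla\Box v,\nabla v\rangle,
\end{equation}
where we have dropped the term $-\gamma(\nabla v,\bar\nabla v)\le0$. For $h=\log u$ we have $\Box h=|\nabla h|^2$, so
$$\Box\big(u|\nabla h|^2\big)\le-u|\nabla\bar\nabla h|^2\le-\tfrac1nu(\Delta h)^2 .$$
Since $\int_X\rho\,\Delta h\,d\mu_t=-\cJ$, the Cauchy-Schwarz inequality and \eqref{eqn:ddt} give $(m\cJ)'\le-m\cJ^2/n+\kappa m\cJ$. Using $m'/m=\kappa-a$, we obtain
$$\cJ'\le-\frac{\cJ^2}{n}+a\cJ .$$
The corresponding equation can be solved explicitly. Put
$$b(t)=\int_s^ta(r)\,dr,\qquad Y(t)=\tau+\int_s^te^{b(r)}dr,\qquad Z=\frac{nY'}{Y}.$$
Then $Z'=-Z^2/n+aZ$ and $Z(s)=n/\tau$, so $\cJ\le Z$. The function $b$ is nondecreasing and $b\le C_0$ by \eqref{eqn:a}. Hence $\tau+t-s\le Y(t)\le e^{b(t)}(\tau+t-s)$. This proves \eqref{eqn:J}. It also shows that $\epsilon(t):=Z(t)-\frac{n}{\tau+t-s}$ satisfies
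\begin{equation}\label{eqn:eps}
\epsilon\ge0,\qquad\int_s^t\epsilon(r)\,dr=n\log\frac{Y(t)}{\tau+t-s}\le nC_0 .
\end{equation}

Next, $\Box(u\log u)=-u|\nabla h|^2$ and $\cE=m^{-1}\int_Xu\log u\,d\mu_t-\log m$. By \eqref{eqn:ddt},
$$\cE'=-\cJ-\int_XS\rho\,(\log\rho-\cE)\,d\mu_t+\int_XS\rho\,d\mu_t .$$
In the middle term we may replace $S$ by $S+\kappa\ge0$, because $\int_X\rho(\log\rho-\cE)\,d\mu_t=0$. The assumed bound on $\rho$ says that $\log\rho-\cE\le\cD$. Therefore $\cE'\ge-\cJ-a\cD-\kappa$, and so
$$\cD'\le a\cD+\epsilon+\kappa .$$
Now \eqref{eqn:D} follows from Gronwall's inequality together with \eqref{eqn:T}, \eqref{eqn:a} and \eqref{eqn:eps}.

\smallskip

\noindent{\bf Step 5.} We bound the heat kernel. Let $H(x,t;y,s)$ be the heat kernel of $\Box$, normalized so that solutions satisfy $u(x,t)=\int_XH(x,t;y,s)u(y,s)\,d\mu_s(y)$. Define
$$M=\sup\big\{(T-t)^{\nu-n}(t-s)^nH(x,t;y,s):\ x,y\in X,\ 0\le s<t\le T\big\}.$$
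This number is finite, since the flow is smooth on $X\times[0,T]$. We claim that $M\le C$.

Choose $(x_1,t_1;y_1,s_1)$ at which the expression is at least $M/2$. Set
$$\delta=T-t_1>0,\qquad\tau=\frac{t_1-s_1}2,\qquad s=s_1+\tau,\qquad L=M\delta^{n-\nu}\tau^{-n}.$$
The functions $v=H(\cdot,s;y_1,s_1)$ and $\tilde v=H(x_1,t_1;\cdot,s)$ are both at most $L$, and $\int_X\tilde v\,d\mu_s=1$. By the semigroup property,
$$2^{-n-1}L\le H(x_1,t_1;y_1,s_1)=\int_Xv\tilde v\,d\mu_s\le L^{1/2}\Big(\int_Xv^2d\mu_s\Big)^{1/2}.$$
We also apply \eqref{eqn:mass} and \eqref{eqn:J} to the solution $H(\cdot,\cdot\,;y_1,s_1)$, the latter on $[s-\tau/2,s]$. Altogether,
$$\int_Xv^2d\mu_s\ge cL,\qquad\int_Xv\,d\mu_s\le e,\qquad\int_X|\nabla v|^2d\mu_s\le L\int_X\frac{|\nabla v|^2}{v}d\mu_s\le\frac{CL}{\tau}.$$

Let $u$ solve $\Box u=0$ on $[s,t_*]$, where $t_*=T-\delta/2$, with initial value
$$u(\cdot,s)=\frac{v^2}{\int_Xv^2d\mu_s}.$$
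Then $u(\cdot,s)\le CL$ and $\cJ(s)\le C/\tau$. By Jensen's inequality,
$$\cE(s)\ge-2\log\int_X\sqrt{u(\cdot,s)}\,d\mu_s=\log\frac{\int_Xv^2d\mu_s}{(\int_Xv\,d\mu_s)^2}\ge\log L-C .$$
Fix $\tau_1=c_1\tau$, with a uniform $c_1\in(0,1]$, so that $\cJ(s)\le n/\tau_1$. On $(s,t_*]$ the maximum principle gives $u\le CL$, and the definition of $M$ gives $u\le2^{\nu-n}L\,\tau^n(t-s)^{-n}$. Since $m(t)\ge c$, it follows that
$$\rho(\cdot,t)\le L_1\Big(\frac{\tau_1}{\tau_1+t-s}\Big)^n,\qquad L_1=CL .$$
So Step 4 applies with the parameters $\tau_1,L_1$, and $\cD(s)\le C$. Put $\sigma=\tau_1+t_*-s\in[\delta/2,1]$. Combining \eqref{eqn:D}, \eqref{eqn:weak} and \eqref{eqn:J}, we get
$$\log(L\tau^n)-n\log\sigma-C\le\cE(t_*)\le\nu\log\big(1+\cJ(t_*)\big)+C\le-\nu\log\sigma+C .$$
Thus $M\delta^{n-\nu}=L\tau^n\le C\sigma^{n-\nu}\le C\delta^{n-\nu}$, which proves the claim.

We can now bound $T$ from below. For $t\in(0,T]$ the claim gives $H(\cdot,t/2;\cdot,0)\le Ct^{-\nu}$. Since $\Box S\ge0$, Jensen's inequality and (ii) imply
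\begin{equation}\label{eqn:kappa}
\kappa(t)\le\kappa(t/2)\le\sup_{x\in X}\Big(\int_XH(x,t/2;y,0)\,S_-(y,0)^q\,d\mu(y)\Big)^{1/q}\le Ct^{-\nu/q}.
\end{equation}
If $T<T_0$, then $1=\int_0^T\kappa\,dt\le CT^{1-\nu/q}$. So $T\ge c$ in all cases, and
\begin{equation}\label{eqn:heat}
H(x,t;y,0)\le C_1t^{-n}\quad\text{for }0<t\le T/2,
\end{equation}
with a uniform constant $C_1$.

\smallskip

\noindent{\bf Step 6.} We deduce the isoperimetric inequality. Let $v_0$ be smooth with $0<v_0<1$, and put
$$m_0=\int_Xv_0\,d\mu,\qquad\eta_0=\int_Xv_0(1-v_0)\,d\mu,\qquad P=\int_X|\nabla v_0|\,d\mu .$$
We will show that
\begin{equation}\label{eqn:goal}
m_0\le C\big(m_0^{\frac1{2n}}P+\eta_0\big)\quad\text{whenever }m_0\le\tfrac35 .
\end{equation}
This implies \eqref{eqn:iso}. Indeed, we may assume $\mu(U)\le1/2$ and let $v_0$ approximate the indicator function of $U$. We can arrange that $m_0\to\mu(U)$, that $\eta_0\to0$, and that $P$ tends to a fixed multiple of $\area_g(\partial U)/\vol_g(X)$.

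Let $v$ solve $\Box v=0$ with initial value $v_0$, so that $0<v<1$. By \eqref{eqn:bochner}, $\Box(t|\nabla v|^2+v^2)\le0$, and hence $|\nabla v|\le t^{-1/2}$. The inequality
$$\big|\nabla|\nabla v|^2\big|^2\le2|\nabla v|^2\big(|\nabla\nabla v|^2+|\nabla\bar\nabla v|^2\big)$$
and \eqref{eqn:bochner} show that $\Box(\varepsilon+|\nabla v|^2)^{1/2}\le0$ for every $\varepsilon>0$. By \eqref{eqn:ddt} and \eqref{eqn:T}, this gives $\int_X|\nabla v|\,d\mu_t\le eP$. Finally, $\Box\big(v(1-v)\big)=2|\nabla v|^2$. We conclude that
\begin{equation}\label{eqn:eta}
\int_X|\nabla v|^2d\mu_t\le\frac{eP}{\sqrt t},\qquad
\eta(t):=\int_Xv(1-v)\,d\mu_t\le C\big(\eta_0+\sqrt t\,P\big).
\end{equation}

Suppose first that $t:=(2C_1m_0)^{1/n}\le T/2$. Then $v(\cdot,t)\le1/2$ by \eqref{eqn:heat}. By \eqref{eqn:mass},
$$c\,m_0\le\int_Xv\,d\mu_t\le2\eta(t),$$
and \eqref{eqn:goal} follows from \eqref{eqn:eta}.

In the remaining case $m_0\ge c$, and it suffices to show $\eta_0+P\ge c$. Define $c_n>0$ by $1+2c_n=(3/2)^{1/n}$. By \eqref{eqn:kappa} we can fix a time $t\in[c,T]$ such that
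$$\exp\int_0^t\kappa(r)\,dr\le\tfrac{10}9,\qquad(1-\Lambda t)(1+2c_n)\ge1+c_n .$$
Then $m=\int_Xv\,d\mu_t$ lies in $[c,2/3]$. Let $Q$ be the function of Step 3 for $\rho=v/m$. By \eqref{eqn:Q}, $-\Delta Q\ge nW$, where $W=(1+c_n)v^{1/n}-1$ is bounded. For any $\lambda>0$, \eqref{eqn:picone} gives
$$\int_XWv^2d\mu_t=\int_X\frac{\lambda Wv^2}{Q+\lambda}d\mu_t+\int_X\frac{QWv^2}{Q+\lambda}d\mu_t\le\lambda\int_X|\nabla v|^2d\mu_t+\frac C\lambda .$$
On the other hand, $v^{2+1/n}\ge v^3\ge v-2v(1-v)$ and $v^2\le v$. Hence
$$\int_XWv^2d\mu_t\ge c_nm-2(1+c_n)\eta(t).$$
Choose a uniform $\lambda$ with $C/\lambda\le c_nm/2$. Then \eqref{eqn:eta} gives $\eta_0+P\ge c$. This proves \eqref{eqn:goal} and the theorem.
\end{proof}

\section{Two examples}\label{section 3}

The examples below show that the scalar curvature hypothesis in Theorem \ref{thm:main} cannot be dropped. In both, the manifold and the K\"ahler class are fixed. Taking products extends them to higher dimensions.

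\medskip

\noindent{\bf Example 3.1.} On a coordinate disk $\{|z|\le1\}$ in a compact Riemann surface, consider the metrics
$$g_\varepsilon=\frac{\varepsilon^2|dz|^2}{|z|^2+\varepsilon^2}.$$
Their densities are at most $1$, so they extend to metrics of a fixed total area with uniformly bounded density. The disk is a geodesic ball of radius $r_\varepsilon\sim\varepsilon\log(1/\varepsilon)$ and area $\pi\varepsilon^2\log(1+\varepsilon^{-2})\sim2\pi\varepsilon r_\varepsilon$. Since $\varepsilon/r_\varepsilon\to0$, the bound $F\le B$ alone does not imply \eqref{eqn:volume}.

\medskip

\noindent{\bf Example 3.2.} Let $X=\mathbb C^2/(\mathbb Z^2+i\mathbb Z^2)$, with coordinates $z_j=x_j+iy_j$, and fix $\varepsilon\in(0,1/4)$. We construct K\"ahler metrics in the class of the standard flat metric, with $|e^F-1|\le3\varepsilon$, for which a hypersurface of arbitrarily small area divides the volume in half. The iteration is a Riesz product, in the spirit of \cite{MM}.

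Let $\mathcal U$ be the set of smooth functions $u(x_1,x_2)$ with the following properties:
\begin{itemize}
\item $u-|x|^2/2$ is even and $\frac12$-periodic in $x_1$, and $1$-periodic in $x_2$;
\item $D^2u>0$ and $|\det D^2u-1|\le3\varepsilon$;
\item $\det D^2u=1$ on $\{x_1=0\}$.
\end{itemize}
Each $u\in\mathcal U$ defines the K\"ahler metric $\sum u_{jk}(dx_jdx_k+dy_jdy_k)$, with density $e^F=\det D^2u$. On $\{x_1=0\}$ we have $D^2u=\mathrm{diag}(1/h,h)$, where $h(x_2)=u_{22}(0,x_2)$. The set $\{0<x_1<1/2\}$ has half of the volume, and its boundary has area $2\ell(u)$, where
$$\ell(u)=\int_0^1\sqrt{h(x_2)}\,dx_2 .$$
We claim that $\inf_{\mathcal U}\ell=0$.

Given $u\in\mathcal U$, we make two modifications near $x_1=0$ and repeat them periodically. Let $0\le\zeta\le1$ be a smooth even function supported in $[-1,1]$ with $\zeta(0)=1$. For a large integer $N$, put
$$\tilde u=u-\frac{\varepsilon h(x_2)}{(2\pi N)^2}\cos(2\pi Nx_2)\,\zeta(\sqrt N x_1).$$
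On the strip $|x_1|\le N^{-1/2}$ we have
$$D^2\tilde u=\mathrm{diag}\Big(\frac1h,\ h\big(1+\varepsilon\,\zeta(\sqrt Nx_1)\cos(2\pi Nx_2)\big)\Big)+O(N^{-1/2}).$$
So for large $N$, $D^2\tilde u>0$ and $|\det D^2\tilde u-1|\le\frac54\varepsilon$ on this strip. Moreover, as $N\to\infty$,
$$\ell(\tilde u)\to\vartheta\,\ell(u),\qquad\vartheta=\int_0^1\sqrt{1+\varepsilon\cos2\pi s}\,ds<1 .$$

The second modification restores the determinant on $\{x_1=0\}$. Let $\xi$ be smooth, even and compactly supported, with $\xi(0)=0$, $\xi''(0)=1$ and $|\xi''|\le1$. Put $d(x_2)=\det D^2\tilde u(0,x_2)$ and
$$\hat u=\tilde u+\frac{1-d(x_2)}{\tilde u_{22}(0,x_2)}\,\frac{\xi(N'x_1)}{N'^2},$$
where $N'$ is chosen large after $N$ is fixed. On the support of the new term,
$$\det D^2\hat u-1=(d-1)\big(1-\xi''(N'x_1)\big)+O(1/N'),$$
which is at most $3\varepsilon$ in absolute value. On $\{x_1=0\}$ we have $\hat u_{22}=\tilde u_{22}$ and $\det D^2\hat u=1$. Thus $\hat u\in\mathcal U$, and $\ell(\hat u)\le\frac{1+\vartheta}2\ell(u)$ if $N$ is large. Iterating from $u=|x|^2/2$ proves the claim.

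\medskip

By \cite{GPSS2}, the metrics of Example 3.2 satisfy a uniform $L^2$-Sobolev inequality. Their Cheeger constants nevertheless tend to zero. So \eqref{eqn:iso} is not a consequence of such inequalities, whatever exponent is put in place of $\frac{2n-1}{2n}$.

\section{Applications of Theorem \ref{thm:main}}\label{section 4}

We first derive the volume and Sobolev estimates, and then treat degenerating classes, cscK metrics and the K\"ahler-Ricci flow. We write $K_X$ also for the class of $-\ric(\Omega)$. A class is called semi-positive if it contains a smooth semi-positive form.

\begin{proof}[Proof of Corollary \ref{cor:main}]
By the coarea formula, \eqref{eqn:iso} implies
$$\inf_{\lambda\in\mathbb R}\|v-\lambda\|_{L^{2n/(2n-1)}(\mu)}\le C\int_X|\nabla v|\,d\mu ;$$
see \cite{Cha}. Applying this to $|v|^{(2n-1)/(n-1)}$ and using H\"older's inequality gives \eqref{eqn:sob}. By approximation, \eqref{eqn:iso} also holds for sets of finite perimeter. So $b(r)=\mu(B_g(x,r))$ satisfies $b'\ge c\,b^{1-\frac1{2n}}$ almost everywhere, as long as $b\le1/2$. Integrating gives \eqref{eqn:volume}.
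\end{proof}

\subsection{Degenerating K\"ahler classes}
We return to the families studied in \cite{GS}. Let $(X,\omega_X)$ be a compact K\"ahler manifold, let $\chi$ be a smooth closed form in a nef class, and put $V_t=\int_X(\chi+t\omega_X)^n$ for $t\in(0,1]$. The volume $V_t$ may tend to zero as $t\to0$.

\begin{corollary}\label{cor:nef}
Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $K_X$ is semi-positive;
\item[(b)] $\chi\ge0$, and $K_X+A[\chi]$ is semi-positive for some $A>0$.
\end{enumerate}
If a K\"ahler metric $\omega\in[\chi+t\omega_X]$ satisfies $\omega^n\le BV_t\,\omega_X^n$ and $R(\omega)\ge-K$, then \eqref{eqn:iso}, \eqref{eqn:volume} and \eqref{eqn:sob} hold with constants independent of $t$ and $\omega$.
\end{corollary}

\begin{proof}
In case (b), choose $\Omega$ with $\ric(\Omega)\le A\chi$ and take $\theta=\chi+t\omega_X$. Then \eqref{eqn:A} holds. Since $\theta\le C\omega_X$, \eqref{eqn:alpha} follows from the H\"ormander-Tian estimate \cite{Ti}.

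In case (a), choose $\Omega$ with $\ric(\Omega)\le0$. Let $\theta=\chi+t\omega_X+\ddbar u_t$ be the K\"ahler metric with $\theta^n=V_t\Omega$ and $\sup_Xu_t=0$. Then \eqref{eqn:A} is clear. Let $\mathcal V_t$ be the largest nonpositive $(\chi+t\omega_X)$-psh function. By \cite[Lemma 2.1]{GS}, which is taken from \cite{FGS,GPTW}, we have $|u_t-\mathcal V_t|\le C$. If $\psi$ is $\theta$-psh, then $\psi'=\psi+u_t$ satisfies $\psi'-\sup_X\psi'\le\mathcal V_t\le u_t+C$. Hence $\sup_X\psi\le\sup_X\psi'+C$, and
$$\psi-\sup_X\psi\ge\psi'-\sup_X\psi'-C .$$
As $\psi'$ is $C\omega_X$-psh, \eqref{eqn:alpha} again holds uniformly. In both cases Theorem \ref{thm:main} and Corollary \ref{cor:main} apply.
\end{proof}

\subsection{Bounded entropy and cscK metrics}
Theorem \ref{thm:main2} follows from Theorem \ref{thm:main}, Corollary \ref{cor:main} and the next lemma. The lemma is a uniform version of the volume form estimate of Chen and Cheng \cite{CC}; for degenerating settings compare \cite{GP,PTT}. We include a proof in order to have the stated dependence of the constant.

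\begin{lemma}\label{lemma entropy}
Assume \eqref{eqn:alpha} and $\ric(\Omega)\ge-A\theta$. If $\omega$ solves \eqref{eqn:MA} with $R\le K$ and $\int_XFe^F\Omega\le B$, then $F\le C(n,A,\alpha,B,K)$.
\end{lemma}

\begin{proof}
Write $\langle F\rangle=\sqrt{1+F^2}$, and solve
$$\theta_\psi^n=b_1^{-1}V\langle F\rangle e^F\Omega,\qquad\theta_u^n=b_2^{-1}Ve^{-\alpha\varphi/2}\Omega,\qquad\sup_X\psi=\sup_Xu=0 .$$
The normalizing constants satisfy $1\le b_1\le B+2$ and $1\le b_2\le A$. By \eqref{eqn:alpha} and Lemma \ref{lemma L infinity}, $|u|\le C$. The function $W=F-(A+2)\varphi+\frac\alpha2\psi+u$ satisfies
\begin{align*}
\Delta W&\ge-K-(A+2)n+\frac\alpha2\tr_\omega\theta_\psi+\tr_\omega\theta_u\\
&\ge-C+c\,\langle F\rangle^{1/n}+c\,e^{-(\alpha\varphi/2+F)/n}.
\end{align*}
At a maximum point of $W$ we get first $|F|\le C$ and then $-\varphi\le C$. So $W\le C$ on $X$, and hence $F\le C-\frac\alpha2\psi$. By \eqref{eqn:alpha}, $e^F$ is bounded in $L^2(\Omega)$, so $\langle F\rangle e^F$ is bounded in $L^{3/2}(\Omega)$. Lemma \ref{lemma L infinity} now bounds $\psi$, and $F\le C$ follows.
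\end{proof}

Suppose that $K_X$ is semi-ample. Jian, Shi and Song \cite{JSS} showed that $K_X+t[\omega_X]$ contains a unique cscK metric $\omega_t$ for all small $t>0$. Guo, Jian, Shi and Song \cite{GJSS} proved that $\omega_t^n\le CV_t\,\omega_X^n$ uniformly in $t$, where $V_t=\int_X\omega_t^n$. The scalar curvature of $\omega_t$ is $-nK_X\cdot[\omega_t]^{n-1}/V_t\ge-n$. So Corollary \ref{cor:nef} gives the following.

\begin{corollary}\label{cor:canonical}
If $K_X$ is semi-ample, the cscK metrics in the classes $K_X+t[\omega_X]$ satisfy \eqref{eqn:iso}, \eqref{eqn:volume} and \eqref{eqn:sob} uniformly as $t\to0$.
\end{corollary}

The complex structure may also degenerate. Let $\pi:\mathcal X\to\mathbb D$ be a $\mathbb Q$-Gorenstein smoothing of a compact klt variety $X_0$, and let $\theta_t$ be the restriction to $X_t=\pi^{-1}(t)$ of a K\"ahler form on $\mathcal X$. A smooth Hermitian metric on a Cartier multiple of $K_{\mathcal X/\mathbb D}$ induces volume forms $\Omega_t$ on the smooth fibers, which we normalize to have mass one. For $|t|$ small we have $-A\theta_t\le\ric(\Omega_t)\le A\theta_t$, because $\ric(\Omega_t)$ is the restriction of a fixed smooth form on $\mathcal X$. It is known that $(\theta_t,\Omega_t)$ satisfies \eqref{eqn:alpha} with $\alpha$ and $A$ independent of $t$ \cite{DGG,Ou,PTT}. A cscK metric in $[\theta_t]$ has $|R|\le nA$, so Theorem \ref{thm:main2} applies.

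\begin{corollary}\label{cor:smoothing}
Let $\omega_t\in[\theta_t]$ be cscK metrics on the smooth fibers $X_t$ whose entropy with respect to $\Omega_t$ stays bounded as $t\to0$. Then \eqref{eqn:iso}, \eqref{eqn:volume} and \eqref{eqn:sob} hold uniformly as $t\to0$.
\end{corollary}

Pan, T\^o and Trusiani \cite{PTT} proved that such metrics exist whenever the Mabuchi functional of $(X_0,\theta_0)$ is coercive. When $n=2$, the $L^2$ norm of the curvature of a cscK metric is determined by the K\"ahler class and the Chern classes. In that case Corollary \ref{cor:smoothing} provides the remaining hypothesis of the orbifold compactness theorem of Tian and Viaclovsky \cite{TV}.

\subsection{Normalized K\"ahler-Ricci flow}
Suppose that $K_X$ is semi-positive, with representative $\chi=-\ric(\Omega)\ge0$, and let $\omega(t)$ solve
$$\partial_t\omega=-\ric(\omega)-\omega,\qquad\omega(0)=\omega_X .$$
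Then $\omega(t)$ lies in the class of $\theta_t=(1-e^{-t})\chi+e^{-t}\omega_X$, and the pairs $(\theta_t,\Omega)$ satisfy \eqref{eqn:A} and \eqref{eqn:alpha} uniformly. The maximum principle bounds $R(\omega(t))$ from below. Moreover, $\omega(t)^n\le C\big(\int_X\theta_t^n\big)\Omega$ by \cite[Section 4.2]{GS}; see also \cite{GPSS1}. Theorem \ref{thm:main} therefore gives the following.

\begin{corollary}\label{cor:flow}
If $K_X$ is semi-positive, the isoperimetric inequality \eqref{eqn:iso} holds along the normalized K\"ahler-Ricci flow with a constant independent of $t\in[0,\infty)$.
\end{corollary}

For such manifolds, this removes both the Ricci curvature assumption and the loss in the exponent from the noncollapsing estimate for the flow in \cite{GS}.

\end{document}
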